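\documentclass[12pt, a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill $\Box$\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mmin}{\mu_{\min}}
\newcommand{\mmax}{\mu_{\max}}

\begin{document}

\title{The Green--Griffiths--Lang conjecture for hypersurfaces with generic moving coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the moving-target form of the Green--Griffiths--Lang conjecture for
generic hypersurfaces of general type in $\PP^n$. It holds in every degree
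$d\geq n+2$, apart from finitely many pairs $(n,d)$, none of them with
$n\leq 6$. The coefficients are only required to avoid one algebraic
differential equation. Every entire solution outside a fixed proper subvariety
then has characteristic function bounded by a constant times that of the
coefficients. Constant coefficients are not covered.
\end{abstract}

\section{Introduction}

\subsection{Geometric context}

The Green--Griffiths--Lang conjecture predicts that the entire curves in a
variety of general type lie in a proper algebraic subset. For a smooth
hypersurface of degree $d$ in $\PP^n$, general type means $d\geq n+2$.
Rousseau \cite{Ro1} determined the invariant jet differentials of order 3 in
dimension 3 in order to approach the case $n=4$. He then proved that entire
curves in a generic threefold of degree $d\geq 593$ are degenerate \cite{Ro2}.
Jet differentials have since given the conjecture for general hypersurfaces of
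large degree in every dimension \cite{DMR,Siu,Br}, with a bound of order $n^4$
in \cite{BK}.

Recently Guo, Hou and Xie proved the conjecture for surfaces \cite{GHX2}. They
also proved that almost every hypersurface of degree $d\geq 2n-2$ is hyperbolic
when $n$ is large \cite{GHX1}. They ask \cite[\S 1.8]{GHX1} what happens for
$n+2\leq d\leq 2n-3$, and whether ``almost every'' can be replaced by a Zariski
open condition. Proofs of the arithmetic and algebraic analogues of the
conjecture have been announced (see the introduction of \cite{GHX2}), but they
do not treat transcendental curves.

We study the problem for \emph{moving targets}, where the coefficients of the
equation are themselves meromorphic functions. This setting is classical in
Nevanlinna theory (see \cite{RS}). For families of curves the height inequality
is due to Yamanoi \cite{Ya}. In higher dimension we reach the threshold $d=n+2$,
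under a condition which is Zariski open on the jets of the coefficients, and
with no hypothesis on the growth of the solution.

\subsection{Main results}

Let $\mathcal{X}=\{(F,x):F(x)=0\}$ be the universal hypersurface, where
$F=\sum a_Ix^I$ runs over the forms of degree $d$ and $x\in\PP^n$. When the
$a_I$ are meromorphic functions on $\C$, put $T_F(r)=\sum_IT(r,a_I)$. A
\emph{solution} is a holomorphic map $f:\C\to\PP^n$ with $F(z;f(z))\equiv0$. We
write $T_f$ for its characteristic function.

\bigskip

\noindent\textbf{Theorem 1.} \textit{Let $n\geq3$ and $d\geq n+2$. If $n\geq7$,
assume $d\geq16$. There are a proper algebraic subset
$\mathcal{Z}\subset\mathcal{X}$, a nonzero differential polynomial
$Q(a,a',\dots,a^{(l)})$ with constant coefficients, and a constant $C$, all
depending only on $n$ and $d$, with the following property. Let $a=(a_I)$ be
meromorphic functions with $Q(a,\dots,a^{(l)})\not\equiv0$, and let $f$ be a
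solution. Then either the curve $(F,f)$ lies in $\mathcal{Z}$, or}
\[
T_f(r)\leq C\,T_F(r)
\]
\textit{for all $r$ outside a set of finite measure.}

\bigskip

After multiplying $Q$ by a polynomial in $a$, we may assume that $\mathcal{Z}$
cuts out a proper subset of the hypersurface $F(z;\cdot)=0$ for $z$ outside a
discrete set. The theorem applies in particular to threefolds in $\PP^4$ of
every degree $d\geq6$. General polynomials of degree $e\geq l$ do not satisfy
$Q$, and a curve with $\liminf T_f(r)/\log r<\infty$ is rational. We obtain:

\bigskip

\noindent\textbf{Corollary.} \textit{Let $n,d$ be as above and let the $a_I$ be
general polynomials of large degree $e$. Every entire solution which does not
lie in $\mathcal{Z}$ is rational, of degree at most $C'(n,d)\,e$.}

\bigskip

A weaker form of degeneracy holds in much greater generality.

\bigskip

\noindent\textbf{Theorem 2.} \textit{Let $Y\subset\PP^N$ be a projective variety
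of dimension $m\geq2$ which is not uniruled. Let
$f=[f_0:\dots:f_N]:\C\to Y$ be Zariski dense. Suppose that $\sum a_if_i=0$,
where the $a_i$ are meromorphic, differentially independent over $\C$, and
satisfy $T(r,a_i)=o(T_f(r))$. Then $f$ lies in a moving linear space of
dimension $m-1$ whose characteristic is $o(T_f(r))$ along a sequence
$r\to\infty$. In particular $f$ lies in a slowly moving proper subvariety of the
hyperplane section.}

\bigskip

These theorems do not settle the original conjecture, because constant
coefficients satisfy $Q=0$. Nor are $\mathcal{Z}$, $Q$ and $C$ effective.

The proof has two parts. A sequence of counterexamples to Theorem 1 defines a
differential field with a height function. In Section 3 we use jets of high
order to show that the limiting solution deforms in every direction of the space
of equations, at no cost in height. In Section 4 we view the hypersurface as a
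hyperplane section of a variety which is not uniruled; this is where $d\geq n+2$
enters. There are more hyperplanes than points, so some deformations fix a point,
and these would produce rational curves. A further argument is needed when the
solution lies in a slowly moving linear space. Section 5 returns to entire
curves.

Varying the equation goes back to Clemens and Voisin (see \cite{Vo,CR}) and, for
jets, to Siu \cite{Siu}. Adding variables is the idea behind the Grassmannian
technique of Riedl and Yang \cite{RY}. Other borrowings are indicated where they
occur.

\section{Preliminaries}

This section sets up heights and slopes on a field of possibly infinite
transcendence degree. The language is a variant of that of globally valued fields
\cite{BDHS}. Heights of this kind are also used in \cite{GHX1}.

\subsection{Polarized fields}

Let $k\subset\C$ be countable and algebraically closed, and let $L$ be a
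countable extension of $k$. All derivations are $k$-linear. A \emph{model} is a
smooth projective $k$-variety $Z$ with an embedding $k(Z)\subset L$. A model $Z'$
is \emph{higher} than $Z$ if $k(Z)\subset k(Z')$ and the induced map $Z'\to Z$ is
a morphism. The models form a countable directed set.

\begin{definition}
A polarization of $L$ is a family of homomorphisms
$\deg:\operatorname{Pic}(Z)\to\mathbb{R}$, one for each model, compatible with
pull-back and non-negative on effective divisors.
\end{definition}

By \cite{BDPP}, $\deg$ is given on each model by a movable curve class. A prime
divisor is \emph{null} if its degree is zero. All components of the pull-back of
a null divisor are null. The \emph{height} $h(x)$ of $x\in\PP^n(L)$ is the degree
of $x^*\OO(1)$ on a model where $x$ is a morphism. An element of $L$ has height
zero if and only if its poles on some model are null. These elements form a
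subfield $k_0$ which is algebraically closed in $L$.

Let $\mathcal{U}$ be open in a model $Z$. We say that $g\in L$ is \emph{bounded
on} $\mathcal{U}$ if, on some higher model, all poles of $g$ which meet the
preimage of $\mathcal{U}$ are null. This remains true on still higher models.

\subsection{Slopes}

A \emph{bundle} $E$ is a vector bundle on a model, identified with its
pull-backs. We use the same letter for its fibre over $L$. Every $L$-subspace of
$E$ is a subbundle on a high enough model. Subspaces, in particular kernels and
images, always carry this structure. An $L$-linear map between bundles is
\emph{bounded} if its poles on some model are null.

Degrees of subbundles of $E$ are bounded above, and
$\deg(A+B)+\deg(A\cap B)\geq\deg A+\deg B$. Consider the largest rank in which
slopes of subbundles approach their supremum. Two subbundles of that rank with
nearly maximal slope must coincide, so the supremum is attained. Hence $E$ has a
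Harder--Narasimhan filtration. Let $E^{\geq\lambda}$ be its step with
$\mmin(E^{\geq\lambda})\geq\lambda>\mmax(E/E^{\geq\lambda})$. We use the
following facts.

\begin{itemize}
\item[(S1)] A bounded bijection does not decrease the degree. If it preserves the
degree, its inverse is bounded. The image of $E$ under a bounded map has
$\mmin\geq\mmin(E)$. So bounded maps respect the filtrations $E^{\geq\lambda}$.
\item[(S2)] $\mmin(E\otimes E')\geq\mmin(E)+\mmin(E')$, and dually for $\mmax$.
This is the tensor product theorem for movable classes \cite{GKP}, applied on a
model where a given quotient is defined.
\item[(S3)] A subspace of a trivial bundle has degree $\leq0$, with equality if
and only if it is defined over $k_0$. Hence, if $\mmin(E)\geq0$ and $\varphi$ is
a bounded map from $E$ to a trivial bundle, then $\varphi(E)$ is defined over
$k_0$ and $\mmin(\ker\varphi)\geq0$.
\end{itemize}

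\noindent A subfield of $L$ inherits a polarization. Slopes \emph{over} a
subfield are computed with the subspaces defined over it.

\begin{theorem}[Campana--P\u{a}un \cite{CP}]\label{CP}
Let $\mathcal{F}$ be a foliation on a projective manifold. If every nonzero
torsion-free quotient of $\mathcal{F}$ has positive degree for a given movable
class, then $\mathcal{F}$ is algebraic and its general leaf has rationally
connected closure.
\end{theorem}

\subsection{Derivations}

A derivation of $L$ restricts to a vector of $T_Z$ for each model $Z$. It is
\emph{bounded} if all these vectors are bounded sections. If $\partial$ is
bounded and $g$ is bounded on $\mathcal{U}$, then $\partial g$ is bounded on
$\mathcal{U}$, since a non-null divisor never maps into a null one. In particular
$\partial k_0\subset k_0$.

For $\lambda\geq0$ let $G^\lambda(L)$ be the space of derivations whose
restriction to every model $Z$ lies in $T_Z^{\geq\lambda}$. Let $G^\lambda_Z$ be
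its image in $T_Z$. An inverse system of finite-dimensional spaces satisfies the
Mittag-Leffler condition. So $G_Z^\lambda$ is the image of $T_{Z'}^{\geq\lambda}$
for all high enough $Z'$, and $\mmin(G_Z^\lambda)\geq\lambda$. We write $G=G^0$.

\begin{lemma}\label{lie}
$G^\lambda(L)$ is closed under the Lie bracket.
\end{lemma}

\begin{proof}
This is Miyaoka's slope argument. Take $Z'$ on which $T_Z^{\geq\lambda}$ is a
subbundle. The local sections $\theta$ of its annihilator give regular 1-forms on
$Z'$. The forms $d\theta$ define a bounded map
$T_{Z'}^{\geq\lambda}\otimes T_{Z'}^{\geq\lambda}\to T_Z/T_Z^{\geq\lambda}$,
which vanishes by (S2). So $\theta([D,D'])=-d\theta(D,D')=0$ for
$D,D'\in G^\lambda$.
\end{proof}

Fix a model $Y$ and let $p=\dim G_Y^\lambda$. Choose $y_1,\dots,y_p\in k(Y)$ and
$D_1,\dots,D_p\in G^\lambda$ with $D_iy_j=\delta_{ij}$. The elements of
$G^\lambda$ which kill the $y_j$ are those which kill $k(Y)$. They form a space
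$\mathcal{K}$, and Lemma \ref{lie} gives $[\mathcal{K},D_i]\subset\mathcal{K}$
and $[D_i,D_j]\in\mathcal{K}$. Let $L_Y$ be the field generated by $k(Y)$ and its
iterated derivatives under the $D_i$. By induction on the order,
\begin{equation}\label{leaf}
\mathcal{K}\text{ kills }L_Y,\quad\text{and the }D_i\text{ commute on }L_Y.
\end{equation}

\section{Algebraic study}

\subsection{Varieties which are not uniruled}

Call a model $Y$ \emph{relatively non-uniruled} if it has a morphism to a model
$Y_0$, with $k(Y_0)\subset k_0$, whose geometric generic fibre is integral and
not uniruled.

\begin{lemma}\label{rc}
If $Y$ is relatively non-uniruled and $\lambda>0$, then $G_Y^\lambda=0$.
\end{lemma}

\begin{proof}
Suppose that $p=\dim G_Y^\lambda>0$. Let $k_1$ be the field of constants of
$G^\lambda$. It is algebraically closed in $L$. It contains $k_0$, because
$g^*T_{\PP^1}$ has degree zero for $g\in k_0$. Embed $Y$ in a projective space
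and let $y$ be its generic point.

We first show that the leaf through $y$ is algebraic, adapting the method of Bost
\cite{Bo} and Bogomolov--McQuillan \cite{BM}. Let $v$ be the vector of monomials
of degree $\leq N$ in affine coordinates of $y$. Let $O_j$ be the $L$-span of the
$D^\beta v$ with $|\beta|\leq j$, a subspace of a trivial bundle. By
\eqref{leaf}, $G^\lambda O_j\subset O_{j+1}$. On a high model $Z$,
differentiation gives bounded surjections
$G^\lambda_Z\otimes O_j/O_{j-1}\to O_{j+1}/O_j$. Hence
$\mmin(O_j/O_{j-1})\geq\lambda j-Nh(y)$. With $\rho_j=\dim O_j/O_{j-1}$ and
$O_\infty=\bigcup O_j$ we get
\[
\sum_j\rho_j(\lambda j-Nh(y))\leq\deg O_\infty\leq0 .
\]
So at least half of $\sum\rho_j$ comes from the indices $j\leq2Nh(y)/\lambda$,
and $\dim O_\infty=O(N^p)$. The space $O_\infty$ is stable under $G^\lambda$,
hence defined over $k_1$. Its dimension therefore bounds the Hilbert function of
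the locus of $y$ over $k_1$. Thus this locus has dimension $p$.

Let $k_2\subset k_1$ be a finitely generated field of definition of the locus,
containing $k(Y_0)$. By \cite[Theorem 2.1]{AK}, the extension $k_2\subset k_2(y)$
comes from a toroidal morphism $Z\to Z_2$ of smooth projective varieties. Let
$\Delta$ be the pull-back of the boundary of $Z_2$. The relative tangent sheaf
$\mathcal{F}$ is a subbundle of $T_Z(-\log\Delta_{\rm red})$, and its fibre over
$L$ is $G_Z^\lambda$.

We compare the two bundle structures on this fibre. Cover $Z$ by finitely many
open sets, on each of which $\Delta$ has an equation $t\in k_2$ and its
components have equations $u$. Fix $J$ and take $Z'\to Z$ birational such that
all the $u^j/t^i$, $0\leq i\leq j\leq J$, are morphisms to $\PP^1$. Let $\nu$ be
a divisorial valuation centred over one of the open sets. Since
$0\leq\nu(u)\leq\nu(t)$, Dirichlet's theorem gives $g=(u^j/t^i)^{\pm1}$ with
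$j\geq1$ and $0\leq\nu(g)\leq\nu(t)/J$. This $g$ is regular at the centre of
$\nu$ on $Z'$. If $\xi\in G_{Z'}^\lambda$ is regular at $\nu$, then
$j\,\xi u/u=\pm\xi g/g$ has valuation at least $-\nu(t)/J$. So the poles of
$G_{Z'}^\lambda\to\mathcal{F}$ are at most $\Delta/J$, and
$\mmin(\mathcal{F})\geq\lambda-\deg\Delta/J>0$ for large $J$.

By Theorem \ref{CP} the general fibre of $Z\to Z_2$ is rationally connected. So
the generic fibre of $Y\to Y_0$ is uniruled, a contradiction.
\end{proof}

\begin{proposition}\label{small}
Let $Y$ be relatively non-uniruled. For $Z$ higher than $Y$, let $\mathcal{K}_Z$
be the kernel of $G_Z\to T_Y$. Then $\deg(G_Z/\mathcal{K}_Z)$ decreases to $0$.
\end{proposition}

\begin{proof}
These degrees are non-negative, and they decrease by (S1). Suppose that they are
all at least $\sigma>0$. Form $L_Y$ with $\lambda=0$. If $Z$ is a model of $L_Y$
higher than $Y$, then \eqref{leaf} shows that $\mathcal{K}_Z=0$ and that $G_Z$ is
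defined over $L_Y$. It has rank $p$ and degree at least $\sigma$. So the step
$T_Z^{\geq\sigma/p}$, computed over $L_Y$, has nonzero image in $T_Y$. Hence
$G^{\sigma/p}(L_Y)_Y\neq0$, contrary to Lemma \ref{rc} for the field $L_Y$.
\end{proof}

\begin{corollary}\label{key}
Let $Y$ be relatively non-uniruled and let $q\in k_0^{\,b}$. Then the subspace
\[
\{Dq\ :\ D\in G,\ D\text{ kills }k(Y)\}\subset L^b
\]
is defined over $k_0$.
\end{corollary}

\begin{proof}
Otherwise it has degree $-\sigma<0$. For high $Z$ it is the image of a bounded
map on $\mathcal{K}_Z$, with kernel $\mathcal{K}'$ say. Then
$\deg(\mathcal{K}_Z/\mathcal{K}')\leq-\sigma$ and $\deg(G_Z/\mathcal{K}')\geq0$.
So $\deg(G_Z/\mathcal{K}_Z)\geq\sigma$, contrary to Proposition \ref{small}.
\end{proof}

\subsection{Jets of a bounded derivation}

Let $\partial$ be a bounded derivation of $L$, and $Z$ a model on which it is not
zero. Let $K_j$ be the field generated by the derivatives of order $\leq j$ of
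$k(Z)$. If $x_1,\dots,x_e$ is a transcendence basis of $K_j/K_{j-1}$, then
$K_{j+1}=K_j(\partial x_1,\dots,\partial x_e)$. So the transcendence degree $e$
does not increase with $j$. Fix $j\geq1$ from which it is constant, and put
$K=K_j$. The $\partial^lx_i$, $l\geq1$, are algebraically independent over $K$,
and
\[
\partial|_K=\xi_0+\sum_{i=1}^e(\partial x_i)\,\xi_i .
\]
Here the $\xi_i$ are derivations of $K$. For $i\geq1$ they kill $K_{j-1}$ and are
dual to the $x_i$, while $\xi_0$ extends $\partial|_{K_{j-1}}$ and kills the
$x_i$. Let $\mathcal{D}$ be their span, of rank $r=e+1$.

The next lemma rests on Demailly's averaging over jet orders \cite{De}. The use
of a single auxiliary polynomial with nearly equal row degrees is taken from the
outline in \cite[\S1.4]{GHX3}, which in turn credits work of OpenAI on Witt jets.

\begin{lemma}\label{jets}
For every model $Z_1$ with $k(Z_1)=K$, the subbundle
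$\mathcal{D}\subset T_{Z_1}$ has degree $\geq0$.
\end{lemma}

\begin{proof}
\emph{The jet algebra.} Let $y_1,\dots,y_r\in K$ have differentials forming a
basis of $\mathcal{D}^*$, with dual basis $E_1,\dots,E_r$. The formal arcs
tangent to $\mathcal{D}$ at the generic point are freely parametrized by the
derivatives $y_i^{(l)}$, $l\geq1$. Their coordinate ring $R=K[y_i^{(l)}]$ does
not depend on $y$. Give $y_i^{(l)}$ weight $l$ and degree 1. For $g\in K$ the
element $g^{(l)}\in R$ has weight $l$ and linear part $\sum(E_ig)y_i^{(l)}$. Its
coefficients in degree $p$ are integer combinations of the
$E_{i_1}\cdots E_{i_p}g$.

For $\phi\in u\mathbb{Q}[u]$ we have the arc
$\gamma_\phi:g\mapsto\sum_l\partial^lg\cdot\phi(u)^l/l!$. Its velocity in the
basis $\xi_i$ is $(\phi',\phi'\gamma_\phi(\partial x_i))$. The independence of
the $\partial^lx_i$ shows that no nonzero $P\in R$ vanishes on all the
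$\gamma_\phi$.

\emph{Charts.} Fix one system $y^0$ as above. Blow up $Z_1$ so that $\mathcal{D}$
becomes a subbundle, and then principalize the ideals of minors of the matrices
$g$ below. We get a model $Z'$ covered by finitely many open sets $\mathcal{U}$
with the following data: regular functions $y$ such that $dy$ is a frame of
$\mathcal{D}^*$, and a factorization
\[
dy^0=g\,dy,\qquad g=S\operatorname{diag}(d_1,\dots,d_r)S',\qquad
S,S'\in GL_r(\OO(\mathcal{U})).
\]
The functions $\det g$ define a divisor $\Gamma$ in the class
$\det\mathcal{D}^*$. Put $\tilde y^{(l)}=S^{-1}(y^0)^{(l)}$. Choose an effective
ample divisor $\Delta$ on $Z'$ such that, for all charts, the $d_i^{\pm1}$ and
the entries of $S^{\pm1}$ have poles at most $\Delta$, and the
$E_{i_1}\cdots E_{i_p}y^0_i$ have poles at most $p\Delta$.

\emph{An auxiliary polynomial.} Fix $0<\varepsilon<1$. Consider the monomials
$\alpha=(\alpha_{il})$, $i\leq r$, $l\leq\kappa$, of weight $N$. Put
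$H=\sum_{l\leq\kappa}1/l$ and $M=\lfloor NH/(r\kappa)\rfloor$. Call $\alpha$
\emph{balanced} if $|\sum_l\alpha_{il}-M|\leq\varepsilon M$ for each $i$. We seek
$P\neq0$, a combination of balanced monomials in the $(y^0)^{(l)}$ whose
coefficients have poles at most $\varepsilon M\Delta$. In each chart we require
that $P$ contain only balanced monomials when written in the $\tilde y^{(l)}$,
and also when written in the $y^{(l)}$.

In either expansion the coefficient of $\alpha$ has poles at most
$(M+|\alpha|)\Delta$. With $\delta=\dim Z'$, the number of unknowns and the
number of linear conditions are therefore respectively
\[
\geq c\,(\varepsilon M)^\delta\,\#\{\alpha\text{ balanced}\}
\qquad\text{and}\qquad
\leq C\sum_{\alpha\text{ not balanced}}(M+|\alpha|)^\delta,
\]
for large $N$, where $c,C$ do not depend on $\varepsilon,\kappa,N$.

As $N\to\infty$ the points $t_{il}=l\alpha_{il}/N$ equidistribute in the standard
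simplex. The ratio $\sum_l\alpha_{il}/M$ becomes the random variable
$X_i=H^{-1}\sum_lr\kappa t_{il}/l$. The variables $r\kappa t_{il}$ are negatively
correlated, with mean 1 and $q$-th moment at most $q!$. So $X_i$ has mean 1,
variance at most $2/H^2$, and $q$-th moment at most $q!$. By the inequalities of
Chebyshev and Cauchy--Schwarz, the unknowns outnumber the conditions if $\kappa$,
and then $N$, is large. Thus $P$ exists.

\emph{Conclusion.} On $\mathcal{U}$, the element $\tilde y_i^{(l)}$ is $d_i$
times a linear form in $y^{(l)}$ with regular coefficients, plus terms of degrees
$p\geq2$ with poles at most $(p+1)\Delta$. Expand a balanced monomial in the
$\tilde y^{(l)}$. A product contributes to a balanced monomial in the $y^{(l)}$
only if its nonlinear factors satisfy $\sum(p-1)\leq2r\varepsilon M$. Hence every
coefficient of $P$ in the variables $y^{(l)}$ is $(\det g)^M$ times a function
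with poles at most $C_r\varepsilon M\Delta$ on $\mathcal{U}$, where $C_r$ depends
only on $r$.

Choose $\phi$ with $P(\gamma_\phi)\neq0$. The $\partial^ly_i$ are bounded on
$\mathcal{U}$. So, up to null divisors,
$\operatorname{div}P(\gamma_\phi)\geq M\Gamma-C_r\varepsilon M\Delta$. Taking
degrees gives $\deg\Gamma\leq C_r\varepsilon\deg\Delta$, and $\varepsilon$ is
arbitrary.
\end{proof}

Put $\pi(Z)=\deg T_Z^{\geq0}$. This is the largest degree of a subbundle of
$T_Z$. The derivation $\partial$ acts on $\Omega_{L/k}$ by the Lie derivative.

\begin{proposition}\label{torsion}
Let $W\subset\Omega_Z$ satisfy $\mmin(W)\geq\lambda>2\pi(Z)$. Then the spaces
$\partial^iW$, $i\geq0$, span a finite-dimensional subspace of $\Omega_{L/k}$.
\end{proposition}

\begin{proof}
Let $Z_1$ be a high model with $k(Z_1)=K$, and let
$\mathcal{D}'=\langle\xi_1,\dots,\xi_e\rangle$. Restriction gives a bounded
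injection $\mathcal{D}/\mathcal{D}'\to T_Z$. For $\xi\in\mathcal{D}'$ the map
$g\mapsto\xi(\partial^jg)$ is a derivation on $k(Z)$, and this gives an injection
$\mathcal{D}'\to T_Z$. It is bounded too. Indeed, for local coordinates $g$ on
$\mathcal{U}\subset Z$, the $\partial^jg$ are bounded on $\mathcal{U}$, and we
may assume that they are morphisms $Z_1\to\PP^1$. So every subbundle of
$\mathcal{D}$ has degree at most $2\pi(Z)$. By Lemma \ref{jets},
$\mmax(\mathcal{D}^*)\leq2\pi(Z)<\lambda$.

Consequently any $W_1\subset\Omega_{Z_1}$ with $\mmin(W_1)\geq\lambda$ lies in
$\mathcal{D}^\perp$. Take $Z_2\to Z_1$ birational such that $\mathcal{D}^\perp$
is a subbundle on $Z_2$. Its local frames $\theta$ are regular forms on $Z_2$
with $\theta(\partial)=0$, so that $\partial\theta=\iota_\partial d\theta$. Since
$\partial$ is bounded, it induces a bounded linear map
$W_1\to\Omega_{Z_2}/W_1$. Hence $W_1+\partial W_1$ is a subspace of
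$\Omega_{Z_2}$ with $\mmin\geq\lambda$.

Start with the image of $W$ and repeat. We find that all the $\partial^iW$ lie in
$\Omega_{K/k}\otimes L$.
\end{proof}

\subsection{Deformation in all directions}

\begin{theorem}\label{lift}
Let $\partial$ be a bounded derivation of $L$ and $Y$ a relatively non-uniruled
model. Let $(c_i)$ be a family of elements of $k_0$ which is differentially
independent over $k$. There is a subfield $L_0$, containing $k_0$ and $k(Y)$,
such that the $dc_i$ are linearly independent on $G(L_0)$.
\end{theorem}

\begin{proof}
Let $L_0$ be the smallest subfield containing $k_0$ and $k(Y)$ with the following
property: for each of its models $Z$, the step $T_Z^{\geq0}$ computed over $L$ is
defined over $L_0$. This step is then the same over $L_0$ as over $L$. In this
proof $G=G(L_0)$.

We claim that $L_0$ has arbitrarily high models with $\pi$ arbitrarily small. Any
finitely generated subfield of $L_0$ lies in a finite tower over $k(Y)$. Each
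stage adjoins either an element $g\in k_0$, or the Pl\"ucker point of
$T_{Z_1}^{\geq0}$ for a model $Z_1$ of the previous stage. The derivations of one
stage which kill the previous one inject boundedly into $g^*T_{\PP^1}$ or into
$\operatorname{Hom}(T_{Z_1}^{\geq0},T_{Z_1}/T_{Z_1}^{\geq0})$. Both bundles have
$\mmax\leq0$. So there are arbitrarily high $Z'$ with
$\mmax(\ker(T_{Z'}\to T_Y))\leq0$. Given $Z$ higher than $Y$, take such a $Z'$
for which $T_{Z'}^{\geq0}\to G_Z/\mathcal{K}_Z$ is onto. The kernel has degree
$\leq0$, so $\pi(Z')\leq\deg(G_Z/\mathcal{K}_Z)$. The claim follows from
Proposition \ref{small}.

Suppose that a nonzero combination $\omega=\sum b_i\,dc_i$ vanishes on $G$. Then
for some model $Z$ of $L_0$ it lies in $W=(T_Z^{\geq0})^\perp$, and $\mmin(W)>0$
over $L$. Pass to a higher $Z'$ with $2\pi(Z')<\mmin(W)$. By Proposition
\ref{torsion} the forms $\partial^l\omega$ are linearly dependent. But
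$\partial^l\omega=\sum b_i\,d(\partial^lc_i)$ plus terms of lower order, and the
$d(\partial^lc_i)$ are independent. This is a contradiction.
\end{proof}

\section{Geometric application to hypersurfaces}

We now prove the algebraic form of Theorem 1.

\begin{theorem}\label{alg}
Let $n,d$ be as in Theorem 1. Let $L$ be a polarized field with a bounded
derivation $\partial$ whose constants lie in $k_0$. Let $(F,x)\in\mathcal{X}(L)$
be generic over $k$. Assume that the coefficients of $F$ belong to an infinite
differentially independent family $(c_i)$ in $k_0$. Then $h(x)=0$.
\end{theorem}

Suppose throughout this section that $h(x)>0$.

\subsection{The locus of the solution}

Let $V\subset\PP^n$ be the locus of $x$ over $k_0$. It is geometrically integral
and of positive dimension. It passes through the generic point of the smooth
hypersurface $F=0$, so it is of general type. Let $\Pi$ be its linear span,
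$s=\dim\Pi$, and $H_V$ its Hilbert function.

\begin{lemma}\label{hilb}
We have $\dim V\geq2$, $s\geq3$, and $H_V(w)\geq(s-1)w^2+2$ for $w\geq1$.
\end{lemma}

\begin{proof}
Suppose that $V$ is a curve, and replace it by its normalization, of genus at
least 2. Bundles on $V$ give bundles on models, well defined up to null divisors.
The derivations which restrict to a multiple of $\partial$ on $k_0$ form the
Kodaira--Spencer extension $0\to T_V\to\mathcal{A}\to\OO_V\to0$. Over $L$, the
derivation $\partial$ is a bounded splitting of it.

If the extension does not split on $V$, all quotients of $\mathcal{A}^*$ have
positive degree on $V$, so $\mathcal{A}^*$ is ample \cite{Ha}. Then $\partial$
defines an $L$-point of $\PP(\mathcal{A}^*)$ of height zero for an ample bundle.
This gives $h(x)=0$, a contradiction.

If the extension splits, the splitting coincides with $\partial$, because
$\deg T_V<0$. The moduli point of $V$ is then $\partial$-constant. So over
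$\overline{k_0}$ the curve descends to the constants, and $\partial$, being the
unique regular lift, kills the descended function field. Taking symmetric
functions of conjugates, we find a constant of $\partial$ in
$k_0(V)\setminus k_0$. This contradicts the hypothesis.

So $\dim V\geq2$, and $s\geq3$ as $V\neq\PP^2$. Cutting by general hypersurfaces
of large degree, we may assume for the last assertion that $V$ is a surface of
general type spanning $\PP^s$. A general hyperplane section has geometric genus
$g$ with $2g-2>\deg V$. By Riemann--Roch and Clifford's theorem,
$\deg V\geq2s-2$. A general section of codimension 2 consists of points in
general linear position in $\PP^{s-2}$. Its Hilbert function is thus at least
$1,\ s-1,\ 2s-3,\ 2s-2,\ 2s-2,\dots$ (see \cite[Ch.~III]{ACGH}). Summing twice
gives the bound.
\end{proof}

We apply Theorem \ref{lift} to a model of $\mathcal{X}$ and replace $L$ by $L_0$.
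This does not change $k_0$ or $V$, and $\partial$ plays no further role. The
$dc_i$ are now independent on $G$.

If $K\subset L$ is finitely generated, the derivations in $G$ which kill $K$ form
a subspace of finite codimension. Hence there are arbitrarily many $c_i$ on which
these derivations take arbitrary values. We call such a tuple \emph{fresh} over
$K$. It is algebraically independent over $K$.

Put $\kappa=n-s$. Order the coordinates so that $\Pi$ is given by
$x_{s+j}=\ell_j(x')$, $1\leq j\leq\kappa$, where $x'=(x_0:\dots:x_s)$. We
identify $\Pi$ with $\PP^s$ and scale the polarization so that $h(x')=1$. Let
$S_i$ be the trivial bundle of forms of degree $i$ on $\PP^s$, and $M_i$ the
subspace of those vanishing at $x'$. Put $F'=F|_\Pi$ and
$P^0_j=(\partial F/\partial x_{s+j})|_\Pi$. Derivations act on the coefficients
of forms, and
\[
DF'=(DF)|_\Pi+\sum_j(D\ell_j)P_j^0 .
\]
If $D$ kills the point $x$, then $D\ell_j\in M_1$. Define
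\begin{gather*}
U=\{DF':D\in G\},\qquad \mathcal{V}=\{DF':D\in G,\ Dx'=0\},\\
\mathcal{T}=\{DF':D\in\operatorname{Der}_kL,\ Dx'=0\}.
\end{gather*}
By (S3), $U$ is defined over $k_0$. Let $e$ be its codimension in $S_d$.

As $D$ runs over $G$, $DF$ runs over all forms. The condition $Dx=0$ has
codimension at most $n$, and it implies $(DF)(x)=0$. Finally $(F,x)$ is generic.
These three facts give
\begin{equation}\label{counts}
e\leq(s+1)\kappa,\qquad \dim M_d/\mathcal{V}\leq n-1+s\kappa,\qquad
\mathcal{T}+\sum_{j=1}^\kappa M_1P_j^0=M_d .
\end{equation}

\subsection{Adding variables}

We need a fact from classical invariant theory. It is the key step in McKay's
propagation theorem (see \cite{Ik}).

\begin{lemma}\label{polar}
A nonzero homogeneous polynomial $\Phi$ of degree $c\leq i$ on $S_i$ does not
vanish on all products $\ell P$ with $\ell\in S_1$, $P\in S_{i-1}$.
\end{lemma}

\begin{proof}
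Let $\tilde\Phi$ be the associated multilinear form, and put
$\varphi=\tilde\Phi(u_1^i,\dots,u_c^i)$, a nonzero polynomial in
$u_1,\dots,u_c\in S_1$. Up to a nonzero constant,
$\tilde\Phi(\ell u_1^{i-1},\dots,\ell u_c^{i-1})$ is obtained from $\varphi$ by
applying successively the polarization operators
$\ell\cdot\partial/\partial u_j$. By the representation theory of
$\mathfrak{sl}_2$, such an operator is injective on polynomials whose degree in
$u_j$ exceeds their degree in $\ell$. This holds at each step, as $c\leq i$.
\end{proof}

\begin{proposition}\label{weights}
We have $\kappa\geq2s-2$.
\end{proposition}

\begin{proof}
We add variables $y_j$ to $x'$ with one of two systems of weights $(w_j)$:
\begin{itemize}
\item[(a)] $\kappa+1$ variables of weight 1;
\item[(b)] if $\kappa\geq1$, one variable of weight 2 and $\kappa-1$ of weight 1.
\end{itemize}
In both cases, for general $P_j\in S_{d-w_j}$,
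\begin{equation}\label{dense}
\mathcal{T}+\sum_jM_{w_j}P_j=M_d .
\end{equation}
In case (a) this follows from \eqref{counts}. In case (b), $M_1P_1^0$ maps onto
$M_d/(\mathcal{T}+\sum_{j\geq2}M_1P_j^0)$. This quotient has dimension at most
$s\leq d-1$. By Lemma \ref{polar}, applied to a maximal minor, $P_1^0$ may be
replaced by a product $\ell P_1$. It remains to note that $M_1\ell\subset M_2$.

The general hypersurface of degree $d$ in the enlarged space is not uniruled. In
case (a) it is a smooth hypersurface in $\PP^{n+1}$. In case (b) it is a
quasi-smooth hypersurface in $\PP(1^n,2)$ with at most one singular point, of the
canonical type $\frac12(1,\dots,1)$. In both cases its canonical sheaf is
$\OO(d-n-2)$.

Take forms $q_j\in S_{w_j}$ and $P_\beta\in S_{d-w\cdot\beta}$, $\beta\neq0$,
whose coefficients are fresh over a field of definition of $x'$, $F'$ and
$\mathcal{T}$. Put
\[
\mathbb{F}=F'+\sum_{\beta\neq0}(y-q)^\beta P_\beta,\qquad p=(x',q(x')),
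\]
and let $P_j$ be the coefficient of $y_j-q_j$. Then $\mathbb{F}(p)=0$, and for
any derivation $D$,
\[
(D\mathbb{F})|_{y=q}=DF'-\sum_j(Dq_j)P_j .
\]
By changing the $DP_\beta$ we can add to $D\mathbb{F}$ any form which vanishes on
$y=q$. The derivation $D$ kills $p$ if and only if $Dx'=0$ and $Dq_j\in M_{w_j}$
for all $j$.

The point $p$ is generic in the enlarged space. By \eqref{dense}, the derivations
killing $p$ move $\mathbb{F}$ in all directions which vanish at $p$. So
$(\mathbb{F},p)$ is the generic point of the universal hypersurface, and
$k(\mathbb{F},p)$ has a relatively non-uniruled model $Y$. By freshness,
\[
\{Dq:D\in G\text{ kills }k(Y)\}=\ker\Big(\bigoplus_jM_{w_j}\to M_d/\mathcal{V}\Big),
\]
where the map is multiplication by $(P_j)$. By Corollary \ref{key} this kernel is
defined over $k_0$. A form over $k_0$ which vanishes at $x'$ vanishes on $V$.
Therefore
\[
\sum_j(H_V(w_j)-1)\leq\dim M_d/\mathcal{V}\leq n-1+s\kappa .
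\]
Case (a) gives $s\leq n-1$, so that case (b) is available. It gives
$H_V(2)\leq n+s=2s+\kappa$. Since $H_V(2)\geq4s-2$, we are done.
\end{proof}

\subsection{Linear spaces of small dimension}

Put $m=d-s-1$, so that $m\geq\kappa+1\geq2s-1$. The degree is now large compared
with $s$, and there is room for a first order argument in the manner of
\cite{Vo,CR}.

\begin{proposition}\label{first}
If $2\leq w<d$ and $H_V(w)>e$, then $m<2w+s-3$.
\end{proposition}

\begin{proof}
As $V$ spans $\PP^s$, every nonzero subspace of $M_1$ has negative degree, by
(S3). Since $\deg M_1=-1$ and $T_{\PP^s}=M_1^*(1)$, we get
\[
\mu:=-\mmin(M_1)<1,\qquad\mmin(T_{\PP^s})>1 .
\]
Also $\mmin(M_i)\geq-\mu$, because $M_i$ is a quotient of $M_1\otimes S_{i-1}$.

The differential $dF'$ does not vanish at $x'$. Otherwise every form in $U$ would
vanish at $x'$, hence on $V$, and then $e\geq H_V(d)\geq H_V(w)$. For
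$P\in S_{d-w}$ over $k_0$ consider the bounded map
\[
\varphi:N=T_{\PP^s}\oplus\OO(w)\to\OO(d),\qquad
\varphi(\xi,\eta)=dF'(\xi)+P(x')\eta .
\]
Let $k_1\subset k_0$ be a finitely generated field of definition of $U$, and take
$J$ forms $P$ which are jointly fresh over $k_1$. The resultant of any $s+1$ of
them is a nonzero element of $k_0$. So at most $s$ of the sections $P(x')$ vanish
along a given non-null divisor. Up to null divisors, the zero divisors of the $J$
maps $\varphi$ thus add up to at most $s$ times that of $dF'$. Taking $J$ large,
we may fix $P$ such that
\begin{equation}\label{eps}
\deg(N/\ker\varphi)>d-(1-\mu).
\end{equation}

As $H_V(w)>e$, there is $q\in S_w$ over $k_1(P)$ with $qP\in U$ and
$q(x')\neq0$. Differentiating with respect to the coefficients of $P$ gives
$qS_{d-w}\subset U+S_wP$. On a high model $Z$ put
\[
\mathcal{E}=\{(D,\dot q,\dot P)\in G_Z\oplus S_w\oplus S_{d-w}\ :\
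DF'=\dot qP+q\dot P\},
\]
and let $\mathcal{E}_0$ be the subspace $\dot P=0$. Both have $\mmin\geq0$ by
(S3). The map $\mathcal{E}/\mathcal{E}_0\to S_{d-w}$ is bijective, and its
inverse is bounded by (S1). Define
\[
\psi:\mathcal{E}\to N,\qquad\psi(D,\dot q,\dot P)=(Dx',\dot q(x')).
\]
Differentiating $F'(x')=0$ gives $\varphi\psi=-q(x')\dot P(x')$.

Put $A=\psi(\mathcal{E}_0)$, $B=\psi(\mathcal{E})$ and $B_0=B\cap\ker\varphi$, so
that $A\subset B_0\subset B$. Then $\deg A\geq0$. Moreover $A$ maps onto
$\OO(w)$, as one sees by taking $\dot q=q$. The bundle $B_0/A$, of rank $b$ say,
is a bounded image of $M_{d-w}$. The line bundle $B/B_0$ is a bounded image of
$S_{d-w}/M_{d-w}=\OO(d-w)$. Hence
\[
\deg B_0\geq-b\mu,\qquad\deg B/B_0\geq d-w,\qquad\deg N=s+1+w .
\]

If $B\neq N$, then $b\leq s-2$. Also $N/B$ is a bounded image of $T_{\PP^s}$, so
its degree exceeds 1. Thus $s+1+w>-(s-2)+(d-w)+1$, which is the assertion.

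If $B=N$, then $B_0=\ker\varphi$ and $b\leq s-1$. By \eqref{eps},
$s+1+w>d-(s-1)$. Thus $m<w+s-1\leq2w+s-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
By Proposition \ref{weights}, $n\geq3s-2\geq7$. So $d\geq16$ by hypothesis. If
$m\leq s+4$, then $m\geq2s-1$ gives $s\leq5$ and $d\leq15$. Hence $m\geq s+5$.
Put $w=\lfloor(m-s+3)/2\rfloor$. Then
\[
4\leq w<d,\qquad2w+s-3\leq m\leq2w+s-2,\qquad3\leq s\leq2w-1 .
\]
By \eqref{counts} and Lemma \ref{hilb},
\[
e\leq(s+1)(m-1)\leq(s+1)(2w+s-3)\leq(s-1)w^2<H_V(w).
\]
For the third inequality, note that the left side minus the right side is convex
in $s$. It equals $2w(4-w)\leq0$ at $s=3$ and $2w(w-1)(4-w)\leq0$ at $s=2w-1$.
Proposition \ref{first} now gives $m<2w+s-3$, a contradiction.
\end{proof}

\section{Entire curves and proofs of Theorems 1 and 2}

We use the First Main Theorem and the lemma on the logarithmic derivative
\cite{NW}. The latter gives $T(r,g')\leq3T(r,g)+O(\log r)$ for meromorphic $g$.
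For a curve $g$ in a projective manifold it gives
\begin{equation}\label{ldl}
\frac1{2\pi}\int_0^{2\pi}\log^+\|g'(re^{i\theta})\|\,d\theta
=O(\log^+T_g(r)+\log r).
\end{equation}
Both hold for large $r$ outside a set of finite measure, with absolute implied
constants.

\bigskip

\begin{proof}[Proof of Theorem 1]
Suppose that the theorem is false, and take $k=\overline{\mathbb{Q}}$. Enumerate
the proper closed $k$-subsets of $\mathcal{X}$, beginning with $x_0=0$. Enumerate
also the nonzero differential polynomials over $k$ in the $a_I$ and in further
variables $b_1,b_2,\dots$, beginning with the derivative of one $a_I$. For each
$i$ there are an equation $F_i$, a solution $f_i$, and polynomials
$b_{ij}\in\C[z]$, almost all zero, such that:
\begin{itemize}
\item $(F_i,f_i)$ lies in none of the first $i$ subsets;
\item $(F_i,b_{ij})$ satisfies none of the first $i$ differential equations;
\item $T_{f_i}(r)\geq i\,\big(T_{F_i}(r)+\sum_jT(r,b_{ij})+\log r\big)$ on a set
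$E_i$ of infinite measure.
\end{itemize}
To see this, view the product of the first $i$ differential polynomials as a
polynomial in the derivatives of the $b_j$, and take a nonzero coefficient as
$Q$. If $Q(F_i)\not\equiv0$, then suitable $b_{ij}$ exist, with number and
degrees bounded in terms of $i$. Moreover $F_i$ is not constant, so
$\log r\leq2T_{F_i}(r)$ for large $r$. It remains to take a counterexample for a
large enough $C$.

Let $\mathcal{R}$ be the ring of differential polynomials over $k$ in the $a_I$,
the $b_j$ and the affine coordinates $x_j/x_0$. Fix a non-principal ultrafilter
on the indices $i$. The elements which vanish on $(F_i,b_{ij},f_i)$ for almost
all $i$ form a prime differential ideal. Let $(L,\partial)$ be the fraction field
of the quotient. The point $(F,x)\in\mathcal{X}(L)$ is generic, and the $a_I$ and
$b_j$ are differentially independent.

Each model $Z$ of $L$ receives, for almost all $i$, a holomorphic curve
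$f_{Z,i}:\C\to Z$. Choose an ultrafilter on $E_i$ which contains the complements
of all sets of finite measure. For a line bundle $A$ on $Z$ put
\[
\deg A=\lim_i\,\lim_{r\in E_i}\frac{T_{f_{Z,i},A}(r)}{T_{f_i}(r)} .
\]
This is finite by the bound on $T(r,g')$. A given divisor does not contain
$f_{Z,i}$ for almost all $i$. So $\deg$ is a polarization, by the First Main
Theorem. We have $h(x)=1$, and the $a_I$ and $b_j$ lie in $k_0$. If
$\partial g=0$, then $g$ is represented by constant functions, so $g\in k_0$.

Finally $\partial$ is bounded. Let $\Delta$ be the polar divisor of $\partial|_Z$
on a model $Z'$ where it defines a morphism to the projective completion of
$T_Z$. Along $f_{Z',i}$, the Weil function of $\Delta$ is
$\log^+\|f_{Z,i}'\|+O(1)$. It is finite everywhere, so the counting function of
$\Delta$ vanishes. Then \eqref{ldl} gives $\deg\Delta=0$.

All the hypotheses of Theorem \ref{alg} hold, and yet $h(x)=1$. This
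contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $k$ contain a field of definition of $Y$. Let $L$ be the differential field
generated over $k$ by the $a_i$ and the ratios of the $f_i$. Polarize it as
above, with the single curve $f$. Here $\log r=o(T_f(r))$ because $a_0$ is not
constant, so $\partial=d/dz$ is bounded. A resolution of $Y$ is a relatively
non-uniruled model, with $Y_0$ a point.

By Theorem \ref{lift}, $Da$ runs over all linear forms as $D$ runs over $G(L_0)$.
The forms $Da$ for which $D$ kills $k(Y)$ make up a subspace of codimension at
most $m$. They vanish at $f$, as we see by differentiating $\sum a_if_i=0$. By
Corollary \ref{key} this subspace is defined over $k_0$. It cuts out a linear
space of dimension at most $m-1$ which contains $f$. Its finitely many
coefficients have characteristic $o(T_f)$ along a common sequence of radii.

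The generic hyperplane section of $Y$ is irreducible of dimension $m-1$. It is
not linear, since $Y$ is not. This gives the last assertion.
\end{proof}

\begin{remark}
1) The pairs left out of Theorem 1 are those with $n\geq7$ and
$n+2\leq d\leq15$. They are excluded only by the final count in the proof of
Theorem \ref{alg}.

2) The motion of the coefficients is used in Theorem \ref{lift}. For constant
coefficients the forms $da_I$ are killed by $\partial$. Proposition \ref{torsion}
then does not prevent a combination of them from lying in a positive subbundle.
This is the point at which the method stops short of the original conjecture.
\end{remark}

\end{document}
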